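\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\mix}{mix}
\newcommand{\rs}{{\upharpoonright}}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bt}{\mathbf t}

\title{The almost disjointness number when the ultrafilter number is $\omega_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
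\maketitle

\begin{abstract}
We prove that $\omega_1=\mathfrak u<\mathfrak a=\mathfrak c=\lambda$ is consistent for every regular cardinal $\lambda\geq\omega_2$. This extends a theorem of Guzm\'an and Kalajdzievski, who obtained the case $\lambda=\omega_2$. No large cardinals are used. The closed almost disjointness number is also equal to $\lambda$ in our model.
\end{abstract}

\section{Introduction}

This paper compares two cardinal invariants that measure how small a maximal family of subsets of $\omega$ can be. One is the \emph{ultrafilter number} $\mathfrak u$, the least number of sets that generate a non-principal ultrafilter. The other is the \emph{almost disjointness number} $\mathfrak a$, the least cardinality of an infinite maximal almost disjoint (\textsf{MAD}) family. The Cohen model satisfies $\mathfrak a<\mathfrak u$. The first model of the opposite inequality is due to Shelah \cite{ShT} (see also \cite{BrU}):

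\begin{theorem}[Shelah]
Assume \textsf{GCH}. If $\kappa$ is measurable and $\kappa<\mu<\lambda$ are regular, then $\mathfrak b=\mathfrak d=\mathfrak u=\mu$ and $\mathfrak a=\mathfrak c=\lambda$ hold in a c.c.c.\ extension.
\end{theorem}

Guzm\'an and Kalajdzievski \cite{GK} removed the measurable cardinal and made $\mathfrak u$ as small as possible, which answered questions of Shelah and of Brendle:

\begin{theorem}[Guzm\'an, Kalajdzievski]
The statement $\omega_1=\mathfrak u<\mathfrak a=\omega_2$ is consistent with \textsf{ZFC}.
\end{theorem}

Their model comes from a countable support iteration of proper forcings, and this method cannot make the continuum larger than $\omega_2$. So one is led to ask:

\begin{problem}
How large can $\mathfrak a$ be if $\mathfrak u=\omega_1$?
\end{problem}

Since $\mathfrak b\leq\mathfrak u$, it is useful to recall what is known for the bounding number. Shelah \cite{Sh84} obtained $\omega_1=\mathfrak b<\mathfrak a=\omega_2$, and Brendle \cite{BrM} obtained $\kappa=\mathfrak b<\mathfrak a=\kappa^+$ for regular uncountable $\kappa$. Larger gaps occur in the template models of \cite{ShT}, where $\mathfrak b\geq\omega_2$, and in the models of Brendle and Fischer \cite{BF}, where $\mathfrak b$ lies above a measurable cardinal of the ground model. We know of no earlier model even of $\mathfrak b=\omega_1$ and $\mathfrak a>\omega_2$. In the other direction, Pelayo G\'omez \cite{PG} recently showed that $\mathfrak d=\omega_1$ implies $\mathfrak a=\omega_1$. We will prove that $\mathfrak u=\omega_1$ puts no bound on $\mathfrak a$:

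\begin{theorem}\label{main}
Assume \textsf{GCH} and let $\lambda\geq\omega_2$ be regular. There is a forcing extension with the same cardinals and cofinalities in which
\[
\omega_1=\mathfrak u<\mathfrak a=\mathfrak a_{closed}=\mathfrak c=\lambda.
\]
\end{theorem}

The plan is as follows. We first add $\omega_1$ Laver reals that generate a $P$-point $\cU$. Along this iteration we build idempotent ultrafilters on a monoid of finite ``moves''. They give rise to a c.c.c.\ forcing that preserves $\cU$ and adds a tower of length $\lambda$, which generates a second ultrafilter $\cW$. A \textsf{MAD} family of size less than $\lambda$ must meet every finite-to-one image of $\cW$, so the real task is to find an image that misses a given almost disjoint family. For this purpose the points of each set in the tower carry labels. A $\sigma$-closed preparatory forcing determines the behaviour of the labels. It makes them a limit of ground model labellings that send $\cW$ into pairwise different members of the family.

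Several ingredients have a history. Blass and Shelah \cite{BS87} were the first to add unsplit reals while preserving $P$-points, and they built ultrafilters along a chain of models in \cite{BS89}. For $\lambda=\omega_2$, a pair of ultrafilters like $\cU$ and $\cW$ was obtained by Br\"auninger and Mildenberger \cite{BM}. Eisworth \cite{Ei} studied preservation of $P$-points by forcing with an idempotent ultrafilter. Our coherent idempotents are modelled on those of Gowers \cite{Go}. Sealing antichains goes back to Jensen \cite{Je}, and a $\sigma$-closed preparation of a c.c.c.\ forcing that imitates a countable support iteration is used in \cite{GKSW}.

\section{Preliminaries and notation}

We refer to \cite{Bl} for cardinal invariants. ``Almost all'' means all but finitely many. If $x$ is an ultrafilter, a property holds for \emph{$x$-most} points if it holds on a set in $x$. Functions act on ultrafilters by taking images.

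The ultrafilters on a monoid form a compact space and a monoid, where $Y\in xy$ means that for $x$-most $\sigma$, for $y$-most $\tau$, we have $\sigma\tau\in Y$. The map $x\mapsto xy$ is continuous. Homomorphisms of monoids induce continuous homomorphisms. We write $1$ for the identity and $\langle g\rangle$ for the least closed subsemigroup containing $g$. By the theorem of Ellis, every nonempty compact Hausdorff semigroup whose multiplication is continuous in the first variable has an idempotent. For all this see \cite{HS}.

Fix a model $V_0$ of \textsf{GCH} and a regular $\lambda\geq\omega_2$. Let $\langle V_\beta\mid\beta\leq\omega_1\rangle$ be the models given by the following finite support iteration. In $V_\beta$ we take a non-principal ultrafilter $\cU_\beta$ on $\omega$ containing $U_\gamma$ for all $\gamma<\beta$. Then we add a generic set $U_\beta=\{m^\beta_0<m^\beta_1<\cdots\}$ for the Laver forcing $\mathbb L(\cU_\beta)$. By genericity, every $W:\omega\to\cU_\beta$ in $V_\beta$ satisfies
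\begin{equation}\label{laver}
U_\beta\setminus(m^\beta_l+1)\subseteq W(m^\beta_l)\quad\text{for almost all }l.
\end{equation}
Put $V=V_{\omega_1}$ and $\cU=\bigcup_\beta\cU_\beta$. Then $V$ satisfies \textsf{GCH}, and $\cU$ is an ultrafilter in $V$, generated by the sets $U_\beta\setminus m$. Every countable set of ordinals in $V$ lies in some $V_\beta$ and is covered by a countable set from $V_0$. From now on $\beta$ and $\gamma$ are countable ordinals, and we work in $V$ unless we say otherwise.

Let $l_\beta(k)$ be the largest $l$ with $m^\beta_l\leq k$, or $0$ if there is none. The \emph{mixture} of a sequence $\bar a=\langle a_n\mid n\in\omega\rangle$ in $\omega^\omega$ is the function
\[
\mix_\beta(\bar a)(k)=a_{l_\beta(k)}(k).
\]
Sequences in $(\omega^\omega)^I$ are mixed coordinatewise. A \emph{vector} is a map $c:\lambda\to\omega^\omega$ such that $c(\xi)$ is the zero function for all but countably many $\xi$.

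\section{States and moves}

A \emph{support} is a nonempty countable closed subset of $\lambda$ that belongs to $V_0$. For a support $A$ and $\zeta\leq\lambda$, let $A(\zeta)=\max(A\cap\zeta)$. This is undefined exactly when $A\cap\zeta=\emptyset$ or $\zeta$ is a limit point of $A$. For each $\theta<\lambda$ of cofinality $\omega$, fix in $V_0$ a cofinal set $L_\theta\subseteq\theta$ of order type $\omega$.

A \emph{state} is a finite partial function $s$ from $\lambda$ to $[\omega\times\omega]^{<\omega}$. States will approximate a sequence of $\lambda$ subsets of $\omega\times\omega$. We let $S_A$ be the set of states $s$ such that $A(\zeta)\in\dom s$ whenever $\zeta\in\dom s\cup\{\lambda\}$ and $A(\zeta)$ is defined. A set $Y\subseteq S_A$ is \emph{based on $A$} if, for $s\in S_A$, the truth of $s\in Y$ depends only on $s\rs A$. Such a set is coded by a countable object, so it lies in some $V_\beta$.

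If $A\subseteq A'$ and $s\in S_{A'}$, then $s\in S_A$ if and only if $s\rs A'\in S_A$. Indeed, for $\zeta\in\dom s\setminus A'$, the ordinal $A(\zeta)$, if defined, is either $A'(\zeta)$ or $A(A'(\zeta))$. It follows that the intersection of two based sets is based on the union of their supports.

A \emph{$\theta$-opening}, where $\cf\theta=\omega$, is a state $t$ with $\max\dom t\in L_\theta$. It is \emph{$A$-good} if $A(\zeta)\in\dom t$ whenever $\zeta\in\dom t$ and $A(\zeta)$ is defined.

\begin{definition}
The set $\Sigma$ of \emph{moves} is the free monoid on the following letters:
\begin{enumerate}
\item pairs $(k,h)$, with a \emph{time} $k\in\omega$ and a \emph{height} $1\leq h\leq\lambda$;
\item triples $(\theta,\beta,t)$, with a \emph{tag} $\beta<\omega_1$ and a $\theta$-opening $t$.
\end{enumerate}
For $1\leq\xi\leq\lambda$, the homomorphism $\pi_\xi:\Sigma\to\Sigma$ replaces $(k,h)$ by $(k,\min(h,\xi))$ and deletes the letters $(\theta,\beta,t)$ with $\theta\geq\xi$. The map $\pi_0$ deletes all letters. We write $\sigma_\xi$ for the set of all $k$ such that some $(k,h)$ with $h>\xi$ occurs in $\sigma$.
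\end{definition}

A vector $c$ and a partial function $\alpha$ from $\lambda$ to $\omega_1$ determine a right action of $\Sigma$ on states:
\begin{enumerate}
\item The letter $(k,h)$ adds the pair $(k,c(\xi)(k))$ to $s(\xi)$ for every $\xi\in\dom s\cap h$.
\item If $\theta\in\dom s$ and $\alpha(\theta)=\beta$, then $(\theta,\beta,t)$ adds to $s$ the part of $t$ that lies above all of $\dom s\cap\theta$. Otherwise this letter does nothing.
\end{enumerate}

\begin{lemma}\label{action}
Let $s$ be a state and $\sigma$ a move.
\begin{enumerate}
\item If $\xi\in\dom s$, then $s\cdot\sigma$, $s\cdot\pi_{\xi+1}\sigma$ and $(s\rs(\xi+1))\cdot\sigma$ agree on $\xi+1$, and $s\cdot\pi_{\xi+1}\sigma$ agrees with $s$ above $\xi$.
\item If $\xi=\max(\dom s\cap\theta)$, then $s\cdot\pi_\theta\sigma=s\cdot\pi_{\xi+1}\sigma$. If $\dom s\cap\theta=\emptyset$, then $s\cdot\pi_\theta\sigma=s$.
\item If $s\in S_A$ and all openings in $\sigma$ are $A$-good, then $s\cdot\sigma\in S_A$, and $(s\cdot\sigma)\rs A$ is determined by $\sigma$, $s\rs A$, $c\rs A$ and $\alpha\rs A$.
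\end{enumerate}
\end{lemma}

\begin{proof}
The first two items are immediate. For the third, it is enough to consider one letter $(\theta,\beta,t)$ with $\theta\in\dom s$. Let $\xi=\max(\dom s\cap\theta)$, or $-1$ if there is none.

If $\theta$ is not a limit point of $A$, then $A\cap(\xi,\theta)=\emptyset$, so nothing changes on $A$. Otherwise $\theta\in A$. Since $s\in S_A$, a point of $A\cap\theta$ is above $\xi$ exactly when it is above all of $\dom s\cap A\cap\theta$, so the change on $A$ is determined as claimed. Finally, suppose that $\zeta$ is added and $A(\zeta)$ is defined. Either $A(\zeta)>\xi$, and it is added too, or it equals $\xi$ or $A(\xi)$, and it is already in $\dom s$.
\end{proof}

A \emph{demand} on a move is a statement of one of three forms:
\begin{itemize}
\item all its times are at least $n$;
\item all its openings are $A$-good;
\item all its $\theta$-openings have $\zeta$ in their domain, where $\zeta<\theta$.
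\end{itemize}
Finitely many demands can always be met by a letter $(\theta,\beta,t)$ with $\max\dom t$ as close to $\theta$ as we like. This is because the closure of a finite set under finitely many maps $\zeta\mapsto A(\zeta)$ is finite.

An ultrafilter $x$ on $\Sigma$ is \emph{admissible} if each demand is met by $x$-most moves. The admissible ultrafilters form a closed submonoid, which each $\pi_\xi$ maps into itself. \emph{All ultrafilters on moves will be admissible.} For $Y$ based on $A$, put
\[
T^{c,\alpha}_xY=\{s\in S_A\mid s\cdot\sigma\in Y\text{ for $x$-most }\sigma\}.
\]
By Lemma \ref{action}, this is an endomorphism of the Boolean algebra of sets based on $A$, and $T^{c,\alpha}_{xy}=T^{c,\alpha}_xT^{c,\alpha}_y$.

We will also need moves that carry their own labels. For $\iota<\omega_1$, an \emph{$\iota$-decorated move} has letters $(k,h,f)$ with $f\in\omega^\iota$ in place of $(k,h)$. Ordinary moves are the case $\iota=0$. Each $d\in(\omega^\omega)^\iota$ gives a homomorphism $d^*$ that decorates $(k,h)$ with $\langle d(i)(k)\mid i<\iota\rangle$ and commutes with all $\pi_\xi$.

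\begin{definition}
A \emph{$\gamma$-test} for $\iota$ is a tuple $(A,c,\alpha,j,\theta,s,Y)\in V_\gamma$ in which $A$ is a support, $c$ is a vector, $\alpha:A\to\gamma+1$, $j$ is a partial map from $A$ to $\iota$, $\theta\leq\lambda$, $s\in S_A$, and $Y$ is based on $A$. Decorated moves act as before, except that $(k,h,f)$ adds $(k,f(j(\xi)))$ at the coordinates $\xi\in\dom j$. A move $\sigma$ \emph{passes} the test if $s\cdot\pi_\theta\sigma\in Y$.

If $\beta\geq\gamma$ and $x$ is an ultrafilter of $V_\beta$ on decorated moves, its \emph{$\gamma$-type} $\tp_\gamma(x)$ is the set of $\gamma$-tests that $x$-most moves pass. We write $x\approx_\gamma x'$ if $\tp_\gamma(x)=\tp_\gamma(x')$.
\end{definition}

\begin{lemma}\label{types}
Let $\gamma\leq\beta$, let $x,y$ be ultrafilters of $V_\gamma$ and let $x',y'$ be ultrafilters of $V_\beta$.
\begin{enumerate}
\item If $x\approx_\gamma x'$ and $y\approx_\gamma y'$, then $xy\approx_\gamma x'y'$ and $\pi_\theta x\approx_\gamma\pi_\theta x'$ for all $\theta$.
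\item If $\theta$ is a limit and $\pi_\xi x\approx_\gamma\pi_\xi x'$ for all $\xi<\theta$, then $\pi_\theta x\approx_\gamma\pi_\theta x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a test, let $Y'$ be the set of $s'\in S_A$ with $s'\cdot\pi_\theta\tau\in Y$ for $y$-most $\tau$. It belongs to $V_\gamma$, and $y'$ defines the same set. Applying $x\approx_\gamma x'$ to the test with $Y'$ in place of $Y$ gives the claim about products. The claim about $\pi_\theta$ is clear, and the second item follows from Lemma \ref{action}(2).
\end{proof}

\section{Systems of idempotent ultrafilters}

For $\xi<\lambda$ and $Z:\Sigma\to\wp(\omega)$, let $M(\xi,Z)$ be the set of moves $\sigma$ such that $\sigma_\xi$ is nonempty and is either contained in or disjoint from $Z(\pi_\xi\sigma)$. An ultrafilter on $\Sigma$ is \emph{monochromatic} if it contains all the sets $M(\xi,Z)$ of its model. This property will give us unsplit reals.

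\begin{definition}
Let $q$ be an ultrafilter on (decorated) moves. A \emph{$q$-system} is a sequence $\langle u_\theta,v_\theta,e_\theta\mid\theta\leq\lambda\rangle$ obtained as follows. Put $u_0=v_0=e_0=1$. For $\theta>0$ we first define $e^-$, $u$ and $v$.
\begin{enumerate}
\item If $\theta=\xi+1$, choose an ultrafilter $x_\xi=\pi_\theta x_\xi$ that concentrates on moves with $\sigma_\xi=\emptyset$ and satisfies $\pi_\xi x_\xi=e_\xi$ and $x_\xi e_\xi=x_\xi$. Put $e^-=e_\xi$, $u=u_\xi$ and $v=v_\xi x_\xi$.
\item If $\theta$ is a limit, put $e^-=1$, and let $u$ and $v$ be cluster points of $u_\xi$ and $v_\xi$ as $\xi\to\theta$.
\end{enumerate}
Let $g=u\,(\pi_\theta q)\,v$, choose $w\in\langle g\rangle$ with $wgw=w$, and put
\[
e_\theta=e^-wg,\qquad u_\theta=e^-wu,\qquad v_\theta=ve_\theta.
\]
We call $e_\lambda$ the \emph{top} of the system. The system is \emph{plain} if $x_\xi=e_\xi$ for all $\xi$.
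\end{definition}

The theorem of Ellis, applied to the operation $(a,b)\mapsto agb$, provides $w$. In fact it provides $w$ in any nonempty closed subset of $\langle g\rangle$ that is closed under this operation.

\begin{lemma}\label{system}
Every $q$-system of $V_\gamma$ has the following properties, for $\xi\leq\theta\leq\lambda$:
\begin{enumerate}
\item $e_\theta=e_\theta e_\theta=u_\theta(\pi_\theta q)v_\theta$, $e_\theta u_\theta=u_\theta$ and $v_\theta e_\theta=v_\theta$.
\item $\pi_\xi$ maps $u_\theta,v_\theta,e_\theta$ to $u_\xi,v_\xi,e_\xi$.
\item $e_\xi e_\theta\approx_\gamma e_\theta\approx_\gamma e_\theta e_\xi$.
\item If $q$ is monochromatic, then so is $e_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1)--(3) by induction on $\theta$. In both cases of the definition $e^-g=g=ge^-$. Hence $e_\theta e^-w=e^-w$, and (1) follows. For $\xi<\theta$ we have $\pi_\xi u=u_\xi$ and $\pi_\xi v=v_\xi$, so $\pi_\xi g=e_\xi$ and $\pi_\xi w=e_\xi$. This gives (2). Item (3) follows from $e^-e_\theta=e_\theta=e_\theta e^-$ at successors and from Lemma \ref{types}(2) at limits.

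For (4), fix $\xi$ and look at step $\theta=\xi+1$. By (2), it suffices to show that $e_\theta$ contains every $M(\xi,Z)$.

First we check this for $g$. Given a move $\rho$, let $Z_\rho(\tau)$ be the set of $k$ such that $k\in Z(\rho\tau\rho')$ for $\pi_\xi v$-most $\rho'$. Then $M(\xi,Z_\rho)\in\pi_\theta q$ for every $\rho$. The factors $u$ and $v$ contribute nothing to $\sigma_\xi$, and $\sigma_\xi$ is finite. Therefore $M(\xi,Z)\in g$.

Call $Z$ \emph{large} if $\sigma_\xi\subseteq Z(\pi_\xi\sigma)$ for $g$-most $\sigma$. For every $Z$, either $Z$ or its pointwise complement is large. Let $K$ be the set of all $y$ such that $\pi_\xi y=e_\xi$ and, for every large $Z$, $y$-most $\sigma$ satisfy $\sigma_\xi\subseteq Z(\pi_\xi\sigma)$. It is closed and contains $g$ and $e_\xi$.

Let $Z$ be large. Since $ge_\xi=g$, the function
\[
\sigma\mapsto\{k\mid k\in Z(\sigma\tau)\text{ for $e_\xi$-most }\tau\}
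\]
is large. Since $e_\xi g=g$, the function $\tau\mapsto Z(\sigma\tau)$ is large for $e_\xi$-most $\sigma$. These two facts take care of the first and of the second factor in a product of members of $K$. So $K$ is a semigroup, and $e_\theta=e_\xi wg\in K$. Finally, $\sigma_\xi\neq\emptyset$ for $e_\theta$-most $\sigma$, because $g$ is a factor.
\end{proof}

A $\gamma$-type is \emph{settled} if it is the type of the top of a system of $V_\gamma$. Working in $V_\gamma$, we attach a settled type $\Lambda_\gamma(\bar\bt)$ to each sequence $\bar\bt=\langle\bt_n\mid n\in\omega\rangle$ of settled $\gamma$-types for the same $\iota$. Choose ultrafilters with the types $\bt_n$, let $q$ be their limit along $\cU_\gamma$, and fix a plain $q$-system. Then $\Lambda_\gamma(\bar\bt)$ is the type of its top.

We come to the main construction. Item (1) below allows us to write $\tp_\gamma(d)$ for $\tp_\gamma(d^*p_\beta)$, where $\beta\geq\gamma$ is any ordinal with $d\in V_\beta$. Item (6) is the one aimed at \textsf{MAD} families: it says that mixtures formed at arbitrarily late stages can have the same type. Item (7) will yield the countable chain condition.

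\begin{proposition}\label{construction}
There are ultrafilters $q_\beta,p_\beta$ of $V_\beta$ on $\Sigma$, for $\beta<\omega_1$, such that $p_\beta$ is the top of a $q_\beta$-system and the following hold.
\begin{enumerate}
\item $p_\beta$ is monochromatic. If $\gamma\leq\beta$, then $p_\beta\approx_\gamma p_\gamma$, and for each $\theta$ of cofinality $\omega$, $p_\beta$-most moves contain a letter of the form $(\theta,\gamma,t)$.

\item Deleting the letters with tag $\beta$ maps $p_\beta$ to $uq_\beta v$, for some $u,v$ in the closed monoid generated by $\{\pi_\theta q_\beta\mid\theta\leq\lambda\}$.

\item Let $\langle Y_n\mid n\in\omega\rangle$ be a sequence in $p_\beta$, let $W:\Sigma\to\cU_\beta$ and let $X\in\cU_\beta$, all in $V_\beta$. For $q_{\beta+1}$-most $\tau$ there is $l\in X$ such that all times of $\tau$ lie in $[m^\beta_l,m^\beta_{l+1})$, $\tau\in Y_{m^\beta_l}$ and $U_\beta\setminus(m^\beta_l+1)\subseteq W(\tau)$.

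\item Let $\bar d\in V_\beta$ be a sequence in $(\omega^\omega)^\iota$ and $d=\mix_\beta(\bar d)$. A $\beta$-test is in $\tp_\beta(d^*q_{\beta+1})$ if and only if it is in $\tp_\beta(d_n)$ for $\cU_\beta$-most $n$.

\item If $\gamma<\beta$, $d\in V_\beta$ and $\tp_\gamma(d^*q_\beta)$ is settled, then it equals $\tp_\gamma(d^*p_\beta)$.

\item Let $\bar\bt\in V_\gamma$ be a sequence of settled $\gamma$-types for $\iota$, each of the form $\tp_\gamma(d)$ for some $d$. For unboundedly many $\beta$, we have $\tp_\gamma(\mix_\beta(\bar d))=\Lambda_\gamma(\bar\bt)$ whenever $\bar d\in V_\beta$ and $\tp_\gamma(d_n)=\bt_n$ for almost all $n$.

\item Let $\cf\theta=\omega$ and let $A\supseteq L_\theta$ be a support with maximum $\theta$. In $V_\beta$, let $c$ be a vector, let $\alpha:A\to\beta+1$ satisfy $\alpha(\theta)=\beta$, and let $D$ be based on $A$. Put $e=\pi_\theta p_\beta$ and assume:
\begin{enumerate}
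\item $D\subseteq T^{c,\alpha}_eD$, and $s\cdot(\theta,\beta,t)\in D$ whenever $s\in D$ and $t$ is $A$-good;
\item given $s\in S_A$ with $\max(\dom s\cap\theta)\in L_\theta$ and finitely many demands, for $e$-most $\sigma$ some letter $o=(\theta,\beta,t)$ meets the demands and satisfies $s\cdot\sigma o\in D$.
\end{enumerate}
Then $T^{c,\alpha}_{p_\beta}D=S_A$.
\end{enumerate}
\end{proposition}

\begin{proof}
We proceed by recursion. All choices are made with a fixed well-order of names, so that the construction up to stage $\beta$ belongs to $V_\beta$. The ultrafilter $q_\beta$ will be monochromatic and will concentrate on moves with tags less than $\beta$. The ultrafilter $p_\beta$ will concentrate on moves with tags at most $\beta$.

\smallskip
\emph{The choice of $q_\beta$.} Let $q_0$ be the image of $\cU_0$ under $k\mapsto(k,\lambda)$. For the other stages we use the following remark. If $Y\in p_\gamma$ and $\xi_1,\dots,\xi_n<\lambda$, then there is a finite $K\subseteq Y$ that meets $\bigcap_iM(\xi_i,Z_i)$ for every choice of $Z_1,\dots,Z_n$. This follows from the compactness of $(\wp(\omega)^\Sigma)^n$ in $V_\gamma$. As $K$ is finite, it has the same property in all later models.

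Suppose that $\beta$ is a limit. By the remark, each $p_\gamma$ with $\gamma<\beta$ extends to a monochromatic ultrafilter of $V_\beta$. Let $q_\beta$ be a cluster point of these extensions as $\gamma\to\beta$.

To define $q_{\beta+1}$, we show that the sets described in (3) and the sets $M(\xi,Z)$ of $V_{\beta+1}$ have the finite intersection property. It is enough to consider one triple $\langle Y_n\rangle,W,X$ and finitely many pairs $(\xi_i,Z_i)$. We may assume that the times of moves in $Y_n$ are at least $n$, and that $W(\tau)$ lies above the times of $\tau$. In $V_\beta$ choose finite sets $K_n\subseteq Y_n$ as in the remark, and apply \eqref{laver} to $n\mapsto\bigcap_{\tau\in K_n}W(\tau)$. For every large $l\in X$, some $\tau\in K_{m^\beta_l}$ is as required. Let $q_{\beta+1}$ contain all these sets. It extends $p_\beta$.

This gives (3). For (4), fix a test and let $Y_n$ consist of those $\tau$ such that, for all $i\leq n$, the move $d_i^*\tau$ passes the test exactly when the test is in $\tp_\beta(d_i)$. If $\tau$ and $l$ are as in (3), then $d^*\tau=d_l^*\tau$ and $l\leq m^\beta_l$, and (4) follows.

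\smallskip
\emph{The choice of $x_\theta$.} Suppose that the $q_\beta$-system has been built up to $e=e_\theta$. If $\cf\theta\neq\omega$, let $x_\theta=e$. Otherwise, consider finitely many tuples $(A_i,c_i,\alpha_i,D_i)$, for $1\leq i\leq n$, that satisfy the hypotheses of (7). Consider also states $s_i\in S_{A_i}$ and finitely many demands, including $A_i$-goodness for each $i$. Form the moves
\[
o_0\,\sigma_1o_1\cdots\sigma_no_n\,\sigma_{n+1},
\]
where each $o_i$ is a letter $(\theta,\beta,t_i)$ meeting the demands. We take $\max\dom t_0$ above all the sets $\dom s_i\cap\theta$. For $i\geq1$ we choose $o_i$, as a function of $\sigma_1,\dots,\sigma_i$, so that $s_i\cdot o_0\sigma_1\cdots\sigma_io_i\in D_i$ if this is possible.

Now take the iterated limit of these moves, with $\sigma_1,\dots,\sigma_{n+1}$ running along $e$ and $\sigma_1$ outermost. By (a) and (b), most moves take each $s_i$ into $D_i$. The image of the limit under $\pi_\theta$ is $e$. Let $x$ be a cluster point of these limits as the finite data grow. It is admissible, and we put $x_\theta=xe$. The ultrafilter $e_{\theta+1}=\pi_{\theta+1}p_\beta$ is a product whose last factor is $x_\theta$, so (7) holds.

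Let $\varepsilon$ delete the letters with tag $\beta$. Then $\varepsilon q_\beta=q_\beta$ and $\varepsilon x_\theta=\varepsilon e_\theta$. By induction on $\theta$, the closed monoid in (2) contains $\varepsilon u_\theta$, $\varepsilon v_\theta$ and $\varepsilon e_\theta$. Since $p_\beta=u_\lambda q_\beta v_\lambda$, we get (2).

For (5), let $d^*q_\beta\approx_\gamma e$, where $e$ is now the top of a system of $V_\gamma$. Consider the set of all $x$ with $d^*x\approx_\gamma\pi_\theta e$ for some $\theta\leq\lambda$. It contains every $\pi_\theta q_\beta$, and it is a monoid by Lemmas \ref{types} and \ref{system}. It is closed, because $\lambda+1$ is compact and $\theta\mapsto\tp_\gamma(\pi_\theta e)$ is continuous by Lemma \ref{action}(2). As $\gamma$-tests ignore the tag $\beta$, item (2) gives $d^*p_\beta\approx_\gamma(\pi_\theta e)\,e\,(\pi_{\theta'}e)\approx_\gamma e$ for some $\theta,\theta'$.

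Item (1) now follows from Lemma \ref{system}(4), from (5) with $\iota=0$, and from the fact that $q_\beta$ is a factor of $p_\beta$ and $x_\theta$ is a factor of $e_{\theta+1}$.

\smallskip
\emph{The choice of $w$.} So far these choices were arbitrary, and we use them to get (6). There are $\omega_1$ pairs $(\gamma,\bar\bt)$ as in (6), each given by a countable sequence of reals. By the usual bookkeeping of names, we can treat each pair at unboundedly many stages $\beta+1>\gamma$.

At such a stage, let $\Phi$ be the set of all the mixtures $\mix_\beta(\bar d)$ mentioned in (6). Say that an ultrafilter $x'$ of $V_{\beta+1}$ \emph{lifts} an ultrafilter $x$ of $V_\gamma$ if $d^*x'\approx_\gamma x$ for all $d\in\Phi$. The lifts of $x$ form a closed set, and lifting respects products and the maps $\pi_\theta$. Take the plain $q$-system that defines $\Lambda_\gamma(\bar\bt)$. By (4), $q_{\beta+1}$ lifts $q$. We build the $q_{\beta+1}$-system, whose terms we mark with primes, so that it lifts the $q$-system term by term.

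At step $\theta$, the ultrafilters $u',v'$ lift $u,v$. For limit $\theta$ this is Lemma \ref{types}(2). For $\theta=\xi+1$ it holds because $\varepsilon x'_\xi=\varepsilon e'_\xi$, so that $x'_\xi$ lifts $e_\xi$. Hence $g'$ lifts $g$.

Every member of $\langle g\rangle$ has a lift in $\langle g'\rangle$. To see this, generate $\langle g\rangle$ in $V_\gamma$ by transfinitely many steps of taking products and closures, and use induction. Products are clear. If $y$ is in the closure of a set of ultrafilters that have lifts, then on any finitely many tests $y$ agrees with one of them. So $y$ has a lift by the compactness of $\langle g'\rangle$.

Thus the lifts of $w$ in $\langle g'\rangle$ form a nonempty closed set. It is closed under $(a,b)\mapsto ag'b$, since $wgw=w$. We choose $w'$ in this set. In the end $p_{\beta+1}$ lifts the top of the $q$-system, which is (6).
\end{proof}

For $Y$ based on $A$ and $\alpha:A\to\omega_1$, let $T^{c,\alpha}_\theta Y$ be the common value of $T^{c,\alpha}_{\pi_\theta p_\beta}Y$ for all large $\beta$. We omit $\alpha$ when it is understood. Note that $T^c_0$ is the identity and that, by Lemma \ref{system},
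\begin{equation}\label{absorb}
T^c_\xi T^c_\theta=T^c_{\max(\xi,\theta)}.
\end{equation}
We say that $Y$ is \emph{$c$-stable} if $Y\subseteq T^c_\theta Y$ for all $\theta\leq\lambda$.

\begin{lemma}\label{core}
Let $C$ be based on $A$, and let $C^\circ=\bigcap_{\theta\leq\lambda}T^c_\theta C$. Then $C^\circ$ is a $c$-stable subset of $C$, and $T^c_\lambda C\subseteq T^c_\lambda C^\circ$.
\end{lemma}

\begin{proof}
It suffices to prove, by induction on $\theta$, that $\bigcap_{\zeta\geq\theta}T^c_\zeta C\subseteq T^c_\theta C^\circ$. Let $s$ be in the left side. If $\dom s\cap\theta=\emptyset$, we are done by Lemma \ref{action}(2).

Otherwise let $\xi=\max(\dom s\cap\theta)$. The same lemma gives $s\in T^c_\zeta C$ for all $\zeta>\xi$. By \eqref{absorb}, $s\in T^c_{\xi+1}T^c_\zeta C$ for all $\zeta\geq\xi$. The states $s\cdot\pi_{\xi+1}\sigma$ have the same domain as $s$ from $\xi$ on. So for these states, membership in all the sets $T^c_\zeta C$ with $\zeta\geq\xi$ reduces to a fixed finite set of values of $\zeta$. Hence
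\[
s\in T^c_{\xi+1}\bigcap_{\zeta\geq\xi}T^c_\zeta C\subseteq T^c_{\xi+1}T^c_\xi C^\circ=T^c_{\xi+1}C^\circ,
\]
and therefore $s\in T^c_\theta C^\circ$.
\end{proof}

\begin{definition}
A set $\cC$ of vectors is a \emph{requirement} if, for all large $\beta$, we have $\mix_\beta(\bar c)\in\cC$ whenever $\bar c\in V_\beta$ is a sequence of vectors with almost all terms in $\cC$. A set of vectors \emph{depends on} $B\subseteq\lambda$ if membership of $c$ in it is determined by $c\rs B$.
\end{definition}

Countable intersections of requirements are requirements. For countable $B$, we view $c\rs B$ as a member of $(\omega^\omega)^\iota$, where $\iota$ is the order type of $B$.

\begin{lemma}\label{req}
The following sets are requirements, if $\bt$ is a settled $\gamma$-type and $Y$ is based on $A$:
\[
\{c\mid\tp_\gamma(c\rs B)=\bt\},\qquad\{c\mid Y\text{ is $c$-stable}\},
\]
\[
\{c\mid Y\text{ is $c$-stable and }T^c_\lambda Y=S_A\}.
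\]
\end{lemma}

\begin{proof}
For the first set, use items (4) and (5) of Proposition \ref{construction}. For the others, let $Y,\alpha\in V_\beta$, with $\alpha$ bounded by $\beta$, and let $c=\mix_\beta(\bar c)$. The ultrafilters $x$ such that $Y\subseteq T^{c,\alpha}_{\pi_\theta x}Y$ for all $\theta$ form a closed monoid. By item (4), it contains every $\pi_\theta q_{\beta+1}$. By item (2), $p_{\beta+1}$ acts as a product $uq_{\beta+1}v$ with $u,v$ in this monoid. So $Y$ is $c$-stable. In the last case $q_{\beta+1}$ takes every state of $S_A$ into $Y$, and hence so does $uq_{\beta+1}v$.
\end{proof}

\section{A preparatory forcing}

We will now add a filter on the set of vectors. It has to respect certain relations, which will later come from almost disjoint families.

\begin{definition}
Let $\Gamma$ be a symmetric relation on $\omega^\omega$. A sequence $z=\langle z_i\mid i<\delta\rangle$ is \emph{$\Gamma$-free} if $(z_i,z_j)\notin\Gamma$ whenever $i\neq j$. We call $\Gamma$ \emph{thin} if:
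\begin{enumerate}
\item the sequence of constant functions is $\Gamma$-free;
\item whenever $z$ is countable and $\Gamma$-free and $i_0,i_1,\dots$ are distinct indices, $z^\frown\mix_\beta\langle z_{i_n}\mid n\in\omega\rangle$ is $\Gamma$-free for all large $\beta$.
\end{enumerate}
\end{definition}

For a set $\cX$ of vectors, a vector $c$ and $\xi\leq\lambda$, define the \emph{section}
\[
\cX[c,\xi]=\{d\mid d\rs\xi\cup c\rs[\xi,\lambda)\in\cX\}.
\]
Sections of requirements are requirements. By recursion on $\eta\leq\lambda$ we define posets $\RR_\eta$, using $\RR_\xi$-names $\dot\Gamma_\xi$ for thin relations that will be specified below.

\begin{definition}\label{defR}
A condition in $\RR_\eta$ is a tuple $r=(B,\alpha,\cF,\langle z^\xi\mid\xi\in B\rangle)$ such that:
\begin{enumerate}
\item $B\subseteq\eta$ is countable, $\alpha:B\to\omega_1$, and each $z^\xi$ is a sequence in $\omega^\omega$ of countably infinite length.
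\item $\cF$ is a proper filter on the set of vectors, with a countable base of requirements that depend on $B$.
\item For all $\cX\in\cF$ and $\xi\leq\lambda$ there is a vector $c$, called a \emph{witness}, with $\cX[c,\xi]\in\cF$. If $\xi\in B$ and $\cX$ depends on $\xi+1$, then for infinitely many $i$ there is a witness with $c(\xi)=z^\xi_i$.
\item For $\xi\in B$, the restriction $r\rs\xi$ is in $\RR_\xi$ and forces that $z^\xi$ is $\dot\Gamma_\xi$-free.
\end{enumerate}
Here $r\rs\xi$ has domain $B\cap\xi$, and its filter $\cF\rs\xi$ is generated by the members of $\cF$ that depend on $\xi$. A stronger condition has larger $B$, $\alpha$ and $\cF$, and it end-extends each $z^\xi$. We put $\RR=\RR_\lambda$.
\end{definition}

The witnessed sections at $\xi$ of a base of $\cF$ form a base of $\cF\rs\xi$, so restrictions of conditions are conditions. Unions of conditions are taken coordinatewise, with the filter generated by the union of the filters.

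\begin{lemma}\label{Rbasic}
Let $\xi\leq\eta\leq\lambda$.
\begin{enumerate}
\item The union of a countable decreasing sequence in $\RR_\eta$ is a condition.
\item If $r\in\RR_\eta$ and $r'\leq r\rs\xi$ in $\RR_\xi$, then $r\cup r'$ is a condition whose restriction to $\xi$ is $r'$. Thus $\RR_\xi$ is a complete suborder of $\RR_\eta$.
\item Any $\zeta\in\eta\setminus B$ can be added to $B$, with any value of $\alpha(\zeta)$.
\item $\RR_\eta$ has the $\omega_2$-chain condition.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item is clear. For the second, consider $\cX\cap\cX'$, where $\cX\in\cF$ and $\cX'\in\cF'$ depends on $\xi$. At ordinals $\zeta\geq\xi$ the witnesses for $\cX$ work. The witnessed section at $\xi$ lies in $\cF'$, and this provides witnesses below $\xi$. For the third item, let $z^\zeta$ list the constant functions.

For (4), let $r$ be a condition and let $\iota$ be the order type of $B$. For $i\leq\iota$, fix a decreasing base $\langle\cX_{i,n}\mid n\in\omega\rangle$ for the restriction of $\cF$ to the first $i$ points of $B$, consisting of sets that depend on these points. Identify $B$ with $\iota$ and record the following:
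\begin{itemize}
\item $\iota$, $\alpha$ and the sequences $z^\xi$;
\item for $j\leq i\leq\iota$ and $n\in\omega$, a function $c\in(\omega^\omega)^{[j,i)}$ and a number $m$ such that the section of $\cX_{i,n}$ by $c$ contains $\cX_{j,m}$;
\item for $i=j+1$, infinitely many such pairs, as provided by Definition \ref{defR}(3).
\end{itemize}
By \textsf{CH} there are $\omega_1$ records. So among $\omega_2$ conditions there are $r,r'$ with the same record such that the increasing bijection from $B$ to $B'$ fixes $\Delta=B\cap B'$.

Given $\cX\in\cF$, $\cX'\in\cF'$ and $\xi$, we find a common witness. Let $I$ be the least interval of ordinals containing $\Delta\setminus\xi$. Outside $I$, the sets $B\setminus\xi$ and $B'\setminus\xi$ are disjoint, so there the two witnesses can be chosen independently. If $I=\emptyset$ we are done. Otherwise, first choose them above $I$. The sets $B\cap I$ and $B'\cap I$ occupy the same positions $[j,i)$. The sections obtained so far contain $\cX_{i,n}$ and $\cX'_{i,n}$ for some $n$, and the recorded witnesses for these agree on $\Delta$. Use them on $I$, and finish independently between $\xi$ and $I$.

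For $\xi=0$ this shows that $\cF\cup\cF'$ generates a proper filter. In general it shows that $(r\cup r')\rs\xi=r\rs\xi\cup r'\rs\xi$. The second half of Definition \ref{defR}(3) holds on $\Delta$ because the records agree, and off $\Delta$ because only one of the two conditions is involved. Clause (4) follows by induction. Hence $r\cup r'$ is a condition.
\end{proof}

The posets $\RR_\eta$ have size at most $\lambda$, and $\lambda^{\omega_1}=\lambda$. Every relation on $\omega^\omega$ in an extension by $\RR$ appears at a stage below $\lambda$. Thinness is absolute between the stages, and the empty relation is thin. So we can choose the names $\dot\Gamma_\eta$ by bookkeeping, in such a way that
\begin{equation}\label{book}
\begin{gathered}
\RR\text{ forces that each thin relation equals }\dot\Gamma_\eta\\
\text{for unboundedly many successor ordinals }\eta<\lambda.
\end{gathered}
\end{equation}

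We say that $r$ is \emph{witnessed in $V_\beta$} if $B,\alpha\in V_\beta$, the values of $\alpha$ are at most $\beta$, and all witnesses in Definition \ref{defR}(3) can be found in $V_\beta$. This holds for all large $\beta$, since only countably many witnesses are needed.

\begin{lemma}\label{add}
Let $r$ be witnessed in $V_\beta$, let $\cC\in\cF$, and let $\cD$ be a requirement that depends on $B$ and contains $\cC\cap V_\beta$. By enlarging only $\cF$, we can extend $r$ to a condition that is witnessed in $V_\beta$ and has $\cD$ in its filter.
\end{lemma}

\begin{proof}
Let $\cF^*$ be generated by the sets $\cX\cap V_\beta$ with $\cX\in\cF$. It is proper, because a witness for $\cX$ at $0$ belongs to $\cX$. For $c\in V_\beta$ we have $\cX[c,\xi]\cap V_\beta\subseteq(\cX\cap V_\beta)[c,\xi]$. In particular, a member of $\cF^*$ that depends on $\xi+1$ contains $\cX\cap V_\beta$ for some $\cX\in\cF$ that depends on $\xi+1$. It follows that $\cF^*$ satisfies Definition \ref{defR}(3) with witnesses in $V_\beta$.

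Now take $\cD$ and a countable base of requirements for $\cF$. Close this family under finite intersections and under the countably many sections needed for that clause. The result generates the desired filter.
\end{proof}

The next result is the heart of the paper.

\begin{proposition}\label{homog}
Let $r=(B,\alpha,\cF,\langle z^\xi\rangle)\in\RR_\eta$. For all large $\gamma$ there are a settled $\gamma$-type $\bt$ and an extension of $r$ in $\RR_\eta$ whose filter contains both $\bigcap\cF$ and $\{c\mid\tp_\gamma(c\rs B)=\bt\}$.
\end{proposition}

\begin{proof}
We use induction on $\eta$. Enumerate $B$ increasingly as $\{\xi_i\mid i<\iota\}$, and let $\eta_i=\sup_{j<i}(\xi_j+1)$ for $i\leq\iota$. For $0<i\leq\iota$, fix a decreasing base $\langle\cX_{i,n}\mid n\in\omega\rangle$ of $\cF\rs\eta_i$ made of requirements that depend on $B\cap\eta_i$. Fix also ordinals $i_n<i$ and vectors $c_{i,n}$ with $\cX_{i,n}[c_{i,n},\eta_{i_n}]\in\cF$, as follows. If $i$ is a limit, the $i_n$ increase to $i$. If $i=j+1$, then $i_n=j$, and the functions $c_{i,n}(\xi_j)$ are terms of $z^{\xi_j}$ with distinct indices. Take $\gamma$ so that $B$ and the array of all $i_n$ and $c_{i,n}$ lie in $V_\gamma$.

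We first plan all the types inside $V_\gamma$. Let $\bt_0=\tp_\gamma(p_\gamma)$ and
\[
\bt_i=\Lambda_\gamma\langle\bt_{i_n}{}^\frown c_{i,n}\mid n\in\omega\rangle.
\]
Here $\bt_{i_n}{}^\frown c_{i,n}$ is the type obtained by appending $c_{i,n}\rs(B\cap[\eta_{i_n},\eta_i))$ to the decorations. It is well defined, because the appended functions can be absorbed into the vector of a $\gamma$-test. It is settled, because appending decorations carries systems to systems. Let $\cD_0$ be the set of all vectors, and for $i>0$ let
\[
\cD_i=\Big\{d\in\bigcap_n\cX_{i,n}\ \Big|\ \tp_\gamma(d\rs(B\cap\eta_i))=\bt_i\Big\}.
\]
These are requirements. We will build a decreasing sequence of conditions $r_i\in\RR_{\eta_i}$ such that $r_i\leq r\rs\eta_i$ and the filter of $r_i$ contains $\cD_i$. Then $r_\iota$ proves the proposition.

Let $r_0=r\rs0$, and suppose that we have $r_j$ for all $j<i$. The sets $\cD_{i_n}$ are then nonempty, and $\cD_{i_n}\subseteq\cX_{i,n}[c_{i,n},\eta_{i_n}]$. By Proposition \ref{construction}(6) and the definition of a requirement, unboundedly many $\beta\geq\gamma$ have the following property:
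\begin{itemize}
\item[$(*)$] If $\bar d\in V_\beta$ and, for almost all $n$, the vector $d_n$ is in $\cD_{i_n}$ and agrees with $c_{i,n}$ from $\eta_{i_n}$ on, then $\mix_\beta(\bar d)\in\cD_i$.
\end{itemize}

\emph{Case 1: $i=j+1$.} Let $\xi=\xi_j$. We extend $r_j$ in $\RR_\xi$ in $\omega$ steps, while choosing functions $a_0,a_1,\dots$. At step $m$, the current condition forces that $z^\xi$ followed by $a_0,\dots,a_{m-1}$ is $\dot\Gamma_\xi$-free. By thinness, we can extend it so that, for all $\beta$ above some fixed ordinal, it forces that appending $\mix_\beta\langle c_{i,n}(\xi)\mid n\in\omega\rangle$ keeps this sequence free. Take such a $\beta$ that satisfies $(*)$ and for which the condition is witnessed in $V_\beta$. Let $a_m$ be the corresponding mixture. If $c(\xi)=a_m$, then $(*)$ gives
\[
\cD_j\cap V_\beta\subseteq\cD_i[c,\xi].
\]
Put $\cD_i[c,\xi]$ into the filter by Lemma \ref{add}.

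After $\omega$ steps, take the union. Add the coordinate $\xi$, with the value $\alpha(\xi)$ and with $z^\xi$ followed by all the $a_m$, and add $\cD_i$ to the filter. The functions $a_m$ provide the witnesses at $\xi$, so this is a condition. It is our $r_i$.

\emph{Case 2: $i$ is a limit.} Start with the union of the $r_j$ for $j<i$. For $m\leq n$, choose $b_{m,n}$ such that $\cD_{i_n}[b_{m,n},\eta_{i_m}]$ is in its filter, and let
\[
\mathcal E_m=\bigcap_{n\geq m}\cD_{i_n}[b_{m,n},\eta_{i_m}].
\]
For $m=0,1,\dots$ in turn, apply the inductive hypothesis to the restriction of the current condition to $\eta_{i_m}<\eta$, and use Lemma \ref{Rbasic}(2). We obtain a condition whose filter contains every $\mathcal E_m$.

Take $\beta$ satisfying $(*)$ such that this condition is witnessed in $V_\beta$ and the array $\langle b_{m,n}\rangle$ is in $V_\beta$. Let $c^m$ be the mixture at $\beta$ of the vectors
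\[
b_{m,n}\rs\eta_{i_n}\cup c_{i,n}\rs[\eta_{i_n},\lambda),
\]
with the zero vector in the places $n<m$. By $(*)$, we have $\mathcal E_m\cap V_\beta\subseteq\cD_i[c^m,\eta_{i_m}]$. Put all these sections into the filter, by applying Lemma \ref{add} to the restrictions to the ordinals $\eta_{i_m}$.

The filter is still generated by sets each of which depends on some $\eta_{i_m}$. So when we add $\cD_i$ to it, the vectors $c^m$ provide the missing witnesses, and the restrictions below $\eta_i$ do not change. The resulting condition is $r_i$.
\end{proof}

\section{A c.c.c.\ forcing based on the ultrafilters}

Let $H\subseteq\RR$ be generic over $V$. It gives a function $\alpha:\lambda\to\omega_1$ and a filter $\cG$ on the set of vectors, namely the unions of the corresponding parts of its conditions. By Proposition \ref{homog}, $\cG$ is $\sigma$-complete. Moreover, for every $Y$ based on $A$, the sequence $\langle T^{c,\alpha\rs A}_\theta Y\mid\theta\leq\lambda\rangle$ is the same for all $c$ in some member of $\cG$. We denote it by $\langle T_\theta Y\mid\theta\leq\lambda\rangle$, and we put $T=T_\lambda$.

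For any countably many based sets, a single vector $c$ and a single large $\beta$ compute these operators. When we speak of a \emph{typical move}, we mean $p_\beta$-most moves, acting through $c$ and $\alpha$, for such a choice. In particular, the $T_\theta$ are Boolean homomorphisms that satisfy \eqref{absorb}.

\begin{definition}
In $V[H]$, let $\PP$ be the set of nonempty based sets $O$ with $O\subseteq TO$, ordered by inclusion. Let $\PP_\eta$ consist of the conditions that are based on a support contained in $\eta$.
\end{definition}

Two conditions are compatible exactly when they intersect.

\begin{lemma}\label{Pbasic}
Let $O\in\PP$ and let $Y$ be based on $A$.
\begin{enumerate}
\item $O\cap S_A$ is a condition.
\item If $O\cap TY\neq\emptyset$, then $O\cap Y\cap TY$ is a condition.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases we only need to show that the set is nonempty. For (2), apply a typical move to a member of $O\cap TY$.

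For (1), let $O$ be based on $A'$ and let $s\in O$. Let $F$ be the closure of $\dom s\cup\{\lambda\}$ under $\zeta\mapsto A(\zeta)$ and $\zeta\mapsto A'(\zeta)$, with $\lambda$ removed. It is finite. The complement of $\dom s$ in $\lambda$ consists of finitely many gaps, each with an upper end in $\dom s\cup\{\lambda\}$.

If the upper end of a gap is not a limit point of $A'$, then the gap misses $A'$. Add to $\dom s$ the points of $F$ in all such gaps, with empty values. The new state is still in $O$. Now apply a typical move. It keeps the state in $O$. It also adds the points of $F$ in the remaining gaps, by admissibility and Proposition \ref{construction}(1). Call the result $s'$.

We claim that $s'\in S_A$. If not, take the least $\zeta\in\dom s'\cup\{\lambda\}$ such that $A(\zeta)$ is defined and not in $\dom s'$. Then $\zeta\notin F\cup\{\lambda\}$, so $\zeta$ was added by an $A$-good opening. That opening did not add $A(\zeta)$, so some $\xi\in[A(\zeta),\zeta)$ was already in the domain. But then $A(\zeta)$ is $\xi$ or $A(\xi)$, contrary to the choice of $\zeta$.
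\end{proof}

It follows that if $O$ is based on $A$ and $A'\supseteq A$, then $T(O\cap S_{A'})$ is a condition based on $A'$ that meets the same conditions as $O$. So we can always enlarge the support of a condition and assume that $O=TO$, in which case $O=T_\theta O$ for all $\theta$. For such an $O$ based on $A$, $s\in O$ and $\xi\in A\cap\dom s$, let
\[
O^{s,\xi}=\{s'\in S_{A\cap(\xi+1)}\mid s'\rs(\xi+1)\cup s\rs(\xi,\lambda)\in O\}.
\]
This set contains $s$. It belongs to $\PP_{\xi+1}$, by Lemma \ref{action}(1) and $O=T_{\xi+1}O$. Any member of $\PP_{\xi+1}$ that meets $O^{s,\xi}$ at a state $s'$ also meets $O$, at the displayed union. We conclude:

\begin{lemma}\label{complete}
$\PP_{\xi+1}$ is a complete suborder of $\PP_\eta$ for $\xi<\eta\leq\lambda$. Hence, if $\PP_{\xi+1}$ is c.c.c.\ and $D$ is predense in $\PP_\eta$, then there is a countable $D_\xi\subseteq D$ such that every member of $\PP_{\xi+1}$ meets a member of $D_\xi$.
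\end{lemma}

\begin{proposition}\label{ccc}
$\RR$ forces that $\PP$ is c.c.c.
\end{proposition}

\begin{proof}
We show by induction that each $\PP_\eta$ is forced to be c.c.c. This is clear for $\eta\leq1$. At limit ordinals $\PP_\eta$ is the union of the earlier posets, so only successors and limits of cofinality $\omega_1$ need an argument.

Let $\eta>0$ and $O_i\in\PP_{\eta+1}$ for $i<\omega_1$. We may assume that $O_i=TO_i$ is based on $A_i\subseteq\eta+1$, that $0,\eta\in A_i$, and that $L_\eta\subseteq A_i$ if $\cf\eta=\omega$. Choose $s_i\in O_i$ with $\dom s_i\subseteq A_i$, and let $\xi_i=\max(\dom s_i\cap\eta)$. If $\cf\eta\neq\omega$, then $\xi_i=A_i(\eta)$. If $\cf\eta=\omega$, then by making a typical move before restricting to $A_i$ we get $\xi_i\in L_\eta$, so we may assume that all the $\xi_i$ are equal. We may also assume that all the $s_i(\eta)$ are equal.

By the inductive hypothesis, there are $i\neq j$ and $s\in O_i^{s_i,\xi_i}\cap O_j^{s_j,\xi_j}$. For $\xi=\max(\xi_i,\xi_j)$, the state $s\rs(\xi+1)\cup\{(\eta,s_i(\eta))\}$ lies in $O_i\cap O_j$.

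\smallskip
Now let $\cf\eta=\omega_1$ and work in $V$. Suppose that $r$ forces that $\dot D$ is a maximal antichain of $\PP_\eta$, whose members satisfy $O=TO$. Take a countable elementary submodel $N$ of a large $H(\chi)$ containing everything relevant, and put $\theta=\sup(N\cap\eta)$. Let $r_0$ be the union of an $N$-generic sequence below $r$. Its domain is contained in $N$, so it does not contain $\theta$.

For each $\xi\in N\cap\eta$, the condition $r_0$ decides a set $D_\xi\in N$ as in Lemma \ref{complete}. Let $D'$ be the union of these sets. Then $D'$ is countable and its members have supports contained in $\theta$. Also, $r_0$ forces that $D'\subseteq\dot D$ and that every member of $\PP_\theta$ meets $\bigcup D'$. Choose a support $A$ with maximum $\theta$ that contains $L_\theta$ and the supports of the members of $D'$. Put $D^*=S_A\cap\bigcup D'$. We will extend $r_0$ to force $TD^*=S_A$. By Lemma \ref{Pbasic}, $D'$ is then predense, so $\dot D=D'$ is countable.

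Let $\xi\in L_\theta$, and let $\mathfrak f$ be a finite set of demands that includes $A$-goodness. Let $Y(\xi,\mathfrak f)$ be the set of $s\in S_{A\cap(\xi+1)}$ such that, for some $\theta$-opening $t$ meeting $\mathfrak f$,
\[
s\rs(\xi+1)\cup t\rs(\xi,\theta)\in\bigcup D'.
\]
Adding $\theta$ to the domain of this state gives a member of $S_A$ and does not affect membership in $\bigcup D'$. So $Y=Y(\xi,\mathfrak f)$ is based on $A\cap(\xi+1)$. We claim that
\begin{equation}\label{dense}
r_0\Vdash TY(\xi,\mathfrak f)=S_{A\cap(\xi+1)}.
\end{equation}

We have $Y\subseteq TY$, because $O=T_{\xi+1}O$ for $O\in D'$. Suppose that $O'=S_{A\cap(\xi+1)}\setminus TY$ is nonempty. Then $O'\in\PP_\theta$, so it meets some $O\in D'$. Take $\xi'\in L_\theta$ above $\xi$, above the support of $O$, and above the ordinals that $\mathfrak f$ demands in a $\theta$-opening. By Lemma \ref{Pbasic}(1), some $s\in O\cap O'$ has $\xi'$ and those ordinals in its domain, and lies in $S_{A'}$ for every support $A'$ mentioned in $\mathfrak f$. Then $t=s\rs(\xi'+1)$ is a $\theta$-opening that meets $\mathfrak f$ and lies in $O\cap O'$. So $t\in Y\cap O'$, which is impossible. This proves \eqref{dense}.

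Use Lemma \ref{Rbasic} and Proposition \ref{homog} to extend $r_0$ \emph{below $\theta$ only}. We arrange that its domain contains $A\cap\theta$, and that its filter contains a set $\cC$ on which $\tp_\gamma(c\rs(A\cap\theta))$ is constant. Here $\gamma$ is so large that it bounds $\alpha\rs(A\cap\theta)$, and that this function and $D'$ are in $V_\gamma$. Then all the sets $Y(\xi,\mathfrak f)$ are in $V_\gamma$ as well. So the condition forces that each $c\in\cC$ computes the operators $T_\zeta$ on these sets and on the members of $D'$.

Choose $\beta\geq\gamma$ such that the condition is witnessed in $V_\beta$. Only now add $\theta$ to its domain, with $\alpha(\theta)=\beta$. Let $c\in\cC\cap V_\beta$. Each member of $D'$ is $c$-stable, and hence so is $D^*$. A $\theta$-opening applied to a state of some $O\in D'$ only adds ordinals above the support of $O$. So hypothesis (a) of Proposition \ref{construction}(7) holds for $D^*$. Hypothesis (b) follows from \eqref{dense} and Lemma \ref{action}. Therefore $T^c_\lambda D^*=S_A$.

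By Lemmas \ref{req} and \ref{add}, we can add to the filter the set of all $c$ such that $D^*$ is $c$-stable and $T^c_\lambda D^*=S_A$. The resulting condition forces $TD^*=S_A$.
\end{proof}

Let $\dot X$ be a $\PP$-name for a subset of a countable set $I$, given by countable antichains $D_i$ for $i\in I$. Take any support $A$ that contains the supports of all their members, and put $Y_i=T(S_A\cap\bigcup D_i)$. Then $T_\theta Y_i=Y_i$ for all $\theta$. Conditions contained in $Y_i$ force $i\in\dot X$, and conditions contained in $S_A\setminus Y_i$ force $i\notin\dot X$. We say that $\langle Y_i\mid i\in I\rangle$ \emph{represents $\dot X$ on $A$}. If $\eta$ is a successor ordinal and $\dot X$ is a $\PP_\eta$-name, we can take $A\subseteq\eta$.

\section{Preservation of the $P$-point}

\begin{proposition}\label{preserve}
$\RR*\dot\PP$ forces that $\cU$ generates an ultrafilter.
\end{proposition}

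\begin{proof}
We work in $V$. Suppose that $r$ forces that $O\in\PP$ and that $\langle Y_n\mid n\in\omega\rangle$ represents $\dot X$ on $A$. We may assume that $O$ is based on $A$ too. For $s\in S_A$, put $X_s=\{n\mid s\in Y_n\}$, and let $C=\{s\in S_A\mid X_s\in\cU\}$.

By Proposition \ref{homog}, we may assume that the domain of $r$ contains $A$, and that its filter contains a set $\cC$ on which the values of the operators $T^c_\theta$ at $O$, $C$ and the $Y_n$ do not depend on $c$. Replacing $\dot X$ by its complement if necessary, we have $O\cap T^c_\lambda C\neq\emptyset$ for $c\in\cC$. The set $C^\circ$ of Lemma \ref{core} is the same for all $c\in\cC$. By that lemma, it is $c$-stable and contains some $s_0\in O$.

Choose $\beta$ such that $r$ is witnessed in $V_\beta$ and $\langle Y_n\rangle,C^\circ\in V_\beta$. Choose $m$ with $U_\beta\setminus m\subseteq X_{s_0}$, and let
\[
E=\{s\in C^\circ\mid U_\beta\setminus m\subseteq X_s\}.
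\]
We claim that $E$ is $c$-stable for every $c\in\cC\cap V_\beta$. Fix $s\in E$ and $\theta\leq\lambda$. For each $n$, the set
\[
K_n=\{\tau\mid s\cdot\pi_\theta\tau\in C^\circ\text{ and }X_{s\cdot\pi_\theta\tau}\cap(n+1)=X_s\cap(n+1)\}
\]
belongs to $p_\beta$. Put $W(\tau)=X_{s\cdot\pi_\theta\tau}$ for $\tau\in K_0$, and $W(\tau)=\omega$ otherwise. By Proposition \ref{construction}(3), for $q_{\beta+1}$-most $\tau$ there is $l$ with $\tau\in K_{m^\beta_l}$ and $U_\beta\setminus(m^\beta_l+1)\subseteq W(\tau)$. The first fact takes care of the points of $U_\beta\setminus m$ up to $m^\beta_l$, and the second takes care of the later ones. So $s\cdot\pi_\theta\tau\in E$. As in Lemma \ref{req}, item (2) of Proposition \ref{construction} transfers this from $q_{\beta+1}$ to $p_{\beta+1}$. This proves the claim.

By Lemmas \ref{req} and \ref{add}, some extension of $r$ forces $E\subseteq TE$. Then $O\cap E$ is a condition, since it contains $s_0$. It is contained in $Y_n$ for all $n\in U_\beta\setminus m$, so it forces $U_\beta\setminus m\subseteq\dot X$.
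\end{proof}

\section{A model of $\omega_1=\mathfrak u<\mathfrak a=\lambda$}

Let $G\subseteq\PP$ be generic over $V[H]$. For successor $\eta$, write $G_\eta=G\cap\PP_\eta$. Every real of $V[H][G]$ belongs to some $V[H][G_\eta]$. For $\eta<\lambda$ define
\[
y_\eta=\big\{j\in\omega\times\omega\ \big|\ \{s\in S_{\{\eta\}}\mid j\in s(\eta)\}\in G\big\},
\]
and let $W_\eta$ be the projection of $y_\eta$ to the first coordinate. A typical move $\sigma$ has large times and satisfies $\emptyset\neq\sigma_\eta\subseteq\sigma_\xi$ for $\xi<\eta$. By Lemma \ref{Pbasic}, it follows that $W_\eta$ is infinite and $W_\eta\subseteq^*W_\xi$.

Suppose that $\langle Y_j\rangle$ represents a name $\dot X$ for a subset of $\omega\times\omega$ on a support $A\subseteq\eta$. For $s\in S_{A\cup\{\eta\}}$, define
\begin{align*}
\mathrm{In}(s,\dot X)&=\{s'\in S_{A\cup\{\eta\}}\mid s'\in Y_j\text{ for all }j\in s'(\eta)\setminus s(\eta)\},\\
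\mathrm{Out}(s,\dot X)&=\{s'\in S_{A\cup\{\eta\}}\mid s'\notin Y_j\text{ for all }j\in s'(\eta)\setminus s(\eta)\}.
\end{align*}
A condition contained in the first set forces $\dot y_\eta\subseteq^*\dot X$. A condition contained in the second forces that $\dot y_\eta\cap\dot X$ is finite.

\begin{lemma}\label{unsplit}
In this situation, $s\in T\,\mathrm{In}(s,\dot X)\cup T\,\mathrm{Out}(s,\dot X)$. Consequently, $\PP$ forces that $\dot X$ does not split $\dot y_\eta$.
\end{lemma}

\begin{proof}
Choose $c$ and $\beta$ that compute $T$ on these two sets, with $\langle Y_j\rangle\in V_\beta$. Using the action given by $c$ and $\alpha\rs A$, define in $V_\beta$
\[
Z(\sigma)=\{k\mid s\cdot\sigma\in Y_{(k,c(\eta)(k))}\}.
\]
For typical $\sigma$, the states $s\cdot\sigma$ and $s\cdot\pi_\eta\sigma$ lie in $S_A$ and agree on $A$. The pairs that $\sigma$ adds at $\eta$ are the $(k,c(\eta)(k))$ with $k\in\sigma_\eta$. So the first statement follows from $M(\eta,Z)\in p_\beta$. The second follows from Lemma \ref{Pbasic}.
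\end{proof}

Applying this to sets of the form $X\times\omega$, we see that the sets $W_\eta\setminus m$ generate an ultrafilter $\cW$ in $V[H][G]$. Any fewer than $\lambda$ members of $\cW$ have a pseudointersection in $\cW$. We need to know how $\cW$ behaves under mixing.

\begin{lemma}\label{slow}
In $V[H][G]$, let $X_n\in\cW$ for almost all $n$. Then $\{k\mid k\in X_{l_\beta(k)}\}\in\cW$ for all large $\beta$.
\end{lemma}

\begin{proof}
Take $X\in\cW$ and an increasing $g$ with $g(n)>n$ such that $X\setminus g(n)\subseteq X_n$ for almost all $n$. Let $I_k=\{n\leq k\mid g(n)>k\}$ and $Z_\beta=\{k\mid I_k\cap U_\beta\neq\emptyset\}$. Each $n$ belongs to only finitely many $I_k$, so the sets $Z_\beta$ are $\subseteq^*$-decreasing.

Suppose that they all belong to $\cW$. Since $\omega_1<\lambda$, they have an infinite pseudointersection $Z$. We may assume that the $I_k$ with $k\in Z$ are pairwise disjoint. If $Z'\subseteq Z$ and $Z\setminus Z'$ are both infinite, then $\bigcup_{k\in Z'}I_k$ splits every $U_\beta$. This contradicts Proposition \ref{preserve}.

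So $X\setminus Z_\beta\in\cW$ for all large $\beta$. If $k$ is a large member of this set and $l=l_\beta(k)$, then $g(l)\leq g(m^\beta_l)\leq k$, and so $k\in X_l$.
\end{proof}

We are ready to deal with almost disjoint families.

\begin{proposition}\label{kill}
In $V[H][G]$, let $\cA$ be an infinite almost disjoint family. For unboundedly many successor ordinals $\eta<\lambda$, there is an infinite $x\subseteq\omega$ that is almost disjoint from every member of $\cA\cap V[H][G_\eta]$ and is not split by any set in $V[H][G_\eta]$.
\end{proposition}

\begin{proof}
We work in $V[H]$, with a name $\dot\cA$ that is forced to be an infinite almost disjoint family. Fix names $\dot J_n$ for distinct members of $\dot\cA$. In the extension, let $\varphi(k,n)$ be the $k$-th element of $J_n$, so that $\varphi(k,n)\geq k$. For $a\in\omega^\omega\cap V$, let $f_a(k)=\varphi(k,a(k))$. The ultrafilter $f_a(\cW)$ is non-principal, so it contains at most one member of $\cA$. Define
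\[
\Gamma=\{(a,b)\mid\text{some condition forces }\dot\cA\cap\dot f_a(\dot\cW)\cap\dot f_b(\dot\cW)\neq\emptyset\}.
\]

\emph{The relation $\Gamma$ is thin.} If $a$ is constantly $n$, then $J_n\in f_a(\cW)$. So the constant functions form a free sequence. Now let $z$ be countable and free, and let the indices $i_n$ be distinct. Argue in any extension by $\PP$. Suppose that $J\in\cA\cap f_{z_i}(\cW)$. Whenever $i_n\neq i$, the set $X_n=\{k\mid f_{z_{i_n}}(k)\notin J\}$ is in $\cW$. By Lemma \ref{slow}, for all large $\beta$ the function $a=\mix_\beta\langle z_{i_n}\mid n\in\omega\rangle$ satisfies $J\notin f_a(\cW)$. There are only countably many $i$, and $\PP$ is c.c.c. Hence a single lower bound for $\beta$ is forced to work for all $i$, as required.

By \eqref{book}, there are unboundedly many successor ordinals $\eta$ such that $\Gamma_\eta=\Gamma$ and $\dot\varphi$ is a $\PP_\eta$-name. Fix one, and let $x=\varphi[y_\eta]$. This set is infinite. By Lemma \ref{unsplit}, no set in $V[H][G_\eta]$ splits it.

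\emph{The set $x$ is almost disjoint from $\cA\cap V[H][G_\eta]$.} Suppose that $\dot J$ is a $\PP_\eta$-name, and that $O$ forces that $\dot J\in\dot\cA$ and that $\dot x\cap\dot J$ is infinite. Let $\langle Y_j\rangle$ represent $\dot X=\dot\varphi^{-1}(\dot J)$ on a support $A\subseteq\eta$, and take $s\in O\cap S_{A\cup\{\eta\}}$. By Lemma \ref{Pbasic}(2), $s\notin T\,\mathrm{Out}(s,\dot X)$. So by Lemma \ref{unsplit}, the set
\[
\cC=\{c\mid s\in T^c_\lambda\,\mathrm{In}(s,\dot X)\}
\]
belongs to $\cG$. It depends on $\eta+1$. Take $r\in H$ that has $\cC$ in its filter and $\eta$ in its domain. By Definition \ref{defR}(3), there are terms $a,b$ of $z^\eta$, with different indices, and a set $\cC'\in\cG$ with the following property: if $c\in\cC'$, then replacing $c(\eta)$ by $a$ or by $b$ gives a member of $\cC$. Since $z^\eta$ is $\Gamma$-free, $(a,b)\notin\Gamma$.

Let $\dot X^a$ name $f_a^{-1}(J)\times\omega$. It is represented by the sets $Y^a_{(k,n)}=Y_{(k,a(k))}$. Let $c\in\cC'$ and let $\beta$ be large. The property above says that for $p_\beta$-most $\sigma$,
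\[
s\cdot\sigma\in Y_{(k,a(k))}\quad\text{for every }k\in\sigma_\eta.
\]
This statement does not involve $c(\eta)$, and it implies $s\cdot\sigma\in\mathrm{In}(s,\dot X^a)$. Hence $s\in T\,\mathrm{In}(s,\dot X^a)$, and the same holds for $b$. By Lemma \ref{Pbasic}(2), some extension of $O$ is contained in $\mathrm{In}(s,\dot X^a)\cap\mathrm{In}(s,\dot X^b)$. It forces
\[
\dot W_\eta\subseteq^*\dot f_a^{-1}(\dot J)\cap\dot f_b^{-1}(\dot J).
\]
So $(a,b)\in\Gamma$, a contradiction.
\end{proof}

This answers the problem from the introduction:

\begin{theorem}\label{model}
$V[H][G]$ has the same cardinals and cofinalities as $V_0$, and it satisfies $\omega_1=\mathfrak u<\mathfrak a=\mathfrak c=\lambda$.
\end{theorem}

\begin{proof}
The first and the last of our three forcings are c.c.c., and the middle one is $\sigma$-closed and $\omega_2$-c.c. In $V[H]$ we have $|\PP|\leq\lambda=\lambda^\omega$, so $\mathfrak c\leq\lambda$ in the final model. Proposition \ref{preserve} gives $\mathfrak u=\omega_1$. Since $\lambda$ is regular, an infinite almost disjoint family of size less than $\lambda$ is contained in $V[H][G_\eta]$ for all large successor $\eta$. By Proposition \ref{kill}, it is not maximal.
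\end{proof}

\section{\textsf{MAD} families that are unions of closed sets}

Following Brendle and Khomskii \cite{BK}, let $\mathfrak a_{closed}$ be the least number of closed subsets of $[\omega]^\omega$ whose union is a \textsf{MAD} family. Clearly $\mathfrak a_{closed}\leq\mathfrak a$. The consistency of $\omega_1=\mathfrak u<\mathfrak a_{closed}=\omega_2$ is shown in \cite{GK} by means of the next result. It is implicit in \cite{BR}, and it is stated and proved in \cite[Section 7]{GK}.

\begin{proposition}[Brendle, Raghavan]\label{BRprop}
If a $P$-point $\mathcal V$ contains no member of a closed almost disjoint family $\mathcal K\subseteq[\omega]^\omega$, then some set in $\mathcal V$ is almost disjoint from all members of $\mathcal K$.
\end{proposition}

We use it in the same way, to finish the proof of Theorem \ref{main}.

\begin{theorem}
$V[H][G]$ satisfies $\mathfrak a_{closed}=\lambda$.
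\end{theorem}

\begin{proof}
Let $\cA=\bigcup_{i<\kappa}\mathcal K_i$ be an infinite almost disjoint family, where $\kappa<\lambda$ and each $\mathcal K_i$ is closed. Take $\eta$ and $x$ as in Proposition \ref{kill}, with $\eta$ so large that every $\mathcal K_i$ is coded in $V'=V[H][G_\eta]$.

We first check that $\mathcal V=\{X\in\wp(\omega)\cap V'\mid x\subseteq^*X\}$ belongs to $V'$. Recall that $x=\varphi[y_\eta]$ with $\varphi\in V'$. So it suffices to show that the truth of $\dot y_\eta\subseteq^*\dot X$ is decided by $G_\eta$, for each $\PP_\eta$-name $\dot X$. Represent $\dot X$ on $A\subseteq\eta$, and let $Y$ be the set of $s\in S_A$ such that, for typical $\sigma$, we have $s\cdot\sigma\in Y_{(k,c(\eta)(k))}$ for all $k\in\sigma_\eta$. This set is based on $A$. For $s\in S_{A\cup\{\eta\}}$, Lemma \ref{unsplit} gives $s\in T\,\mathrm{In}(s,\dot X)$ if $s\in Y$, and $s\in T\,\mathrm{Out}(s,\dot X)$ otherwise. By Lemma \ref{Pbasic}, conditions contained in $Y$ force $\dot y_\eta\subseteq^*\dot X$, and conditions contained in $S_A\setminus Y$ force the opposite. Such conditions are dense in $\PP_\eta$.

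Thus $\mathcal V$ is an ultrafilter of $V'$ that contains no member of $\cA$. We claim that it is a $P$-point there. Otherwise, $V'$ has a partition $\langle I_n\mid n\in\omega\rangle$ of $\omega$ such that $\mathcal V$ contains no $I_n$ and no set $\bigcup_n(I_n\cap g(n))$ with $g\in V'$. Then $x$ meets infinitely many $I_n$. Send $n$ to $\min(x\cap I_{n'})$, where $n'\geq n$ is least with $x\cap I_{n'}\neq\emptyset$. This function dominates $V'$. But a real dominating $V$ yields a set that splits every $U_\beta$, contrary to Proposition \ref{preserve}.

By Proposition \ref{BRprop} in $V'$, for each $i$ some $X_i\in\mathcal V$ is almost disjoint from all members of $\mathcal K_i$. This is a $\mathbf\Pi^1_1$ statement, so it remains true in $V[H][G]$. Since $x\subseteq^*X_i$ for all $i$, the family $\cA$ is not maximal.
\end{proof}

\section{Open Problems}

Our proof uses the regularity of $\lambda$ to capture small families in an initial part of the forcing. We do not know whether this is necessary.

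\begin{problem}
Is it consistent that $\mathfrak u=\omega_1$ and $\mathfrak a$ is singular?
\end{problem}

The tower $\langle W_\eta\mid\eta<\lambda\rangle$ makes the splitting number equal to $\lambda$ in our model. This suggests the following:

\begin{problem}
Is it consistent that $\mathfrak u=\mathfrak s=\omega_1$ and $\mathfrak a>\omega_2$?
\end{problem}

\end{document}
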